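\documentclass[11pt]{article}

\title{Strictly pseudoconvex hypersurfaces\\ without closed characteristics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{amsthm}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\op}{\operatorname}
\newcommand{\Lev}{\mathcal{L}}
\renewcommand{\Re}{\op{Re}}
\renewcommand{\Im}{\op{Im}}
\renewcommand{\epsilon}{\varepsilon}

\begin{document}

\maketitle

\begin{abstract}
Every compact convex hypersurface in $\C^n$ carries a closed characteristic of the standard symplectic form. We show that this fails if convexity is replaced by its complex analogue. For every $n\ge 3$ we construct a smooth strictly pseudoconvex hypersurface in $\C^n$, diffeomorphic to a sphere, with no closed characteristic. In particular, the Weinstein conjecture does not extend to boundaries of weak symplectic fillings in $\R^{2n}$. The main ingredient is a Hamiltonian plug which is strictly pseudoconvex for the standard complex structure.
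\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

Much of what is known about periodic orbits on a prescribed energy level in $\R^{2n}$ depends on some form of convexity. Weinstein \cite{wei78} found a periodic orbit on every compact convex level, and Rabinowitz \cite{rab} on every star-shaped level. Viterbo \cite{vit} extended this to hypersurfaces of contact type, proving the Weinstein conjecture \cite{wei79} in $\R^{2n}$. With no geometric hypothesis, there are still periodic orbits on almost every compact level \cite{hz,str}.

An individual level, however, can be free of periodic orbits. Smooth examples in $\R^{2n}$ with $n\ge 3$ are due to Ginzburg \cite{gin95,gin97} and Herman \cite{her}; see also \cite{ker}. In $\R^4$, Ginzburg--G\"urel \cite{gg} gave an example of class $C^2$, and a smooth one appeared recently in \cite{four}. Closest to our subject, Cieliebak \cite{cie} showed in high dimensions that the Weinstein conjecture fails for hypersurfaces of ``confoliation type'', where the contact condition is allowed to degenerate.

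In this paper we consider a different weakening of convexity, namely strict pseudoconvexity in $\R^{2n}=\C^n$. Its relation to symplectic convexity was examined by Eliashberg--Gromov \cite{eg}. It is an open condition, it makes the Hamiltonian flow transverse to a contact structure, and it gives the maximum principle for holomorphic curves. One can therefore ask whether it forces a periodic orbit. As far as we know this was open for every $n\ge 2$, and the constructions cited above do not control the Levi form. We show that the answer is no when $n\ge 3$.

\subsection{Statement of the main result}

Let $\omega_0=\sum_j dx_j\wedge dy_j$ be the standard symplectic form on $\C^n$, and let $Y\subset\C^n$ be a smooth real hypersurface. A {\bf characteristic\/} of $Y$ is a leaf of the line field $\op{Ker}(\omega_0|_Y)$. If $Y$ is a regular level of a function, then its characteristics are the trajectories of the Hamiltonian flow on that level.

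For a real function $F$ and a vector $v\in\C^n$, define the {\bf Levi form\/}
\[
\Lev F(v)=D^2F(v,v)+D^2F(iv,iv).
\]
The function $F$ is {\bf strictly plurisubharmonic\/} if $\Lev F(v)>0$ for all $v\neq 0$.

\begin{definition}
A cooriented hypersurface, given locally as $\{F=0\}$ with coorientation $dF\neq 0$, is {\bf strictly pseudoconvex\/} if $\Lev F(v)>0$ for every $v\neq 0$ with $dF(v)=dF(iv)=0$. A closed connected hypersurface is always cooriented outward.
\end{definition}

\begin{theorem}
\label{thm:main}
Let $n\ge 3$. Every neighborhood of the unit sphere in $\C^n$ contains a $C^\infty$ strictly pseudoconvex hypersurface which is diffeomorphic to $S^{2n-1}$ and has no closed characteristic.
\end{theorem}

Both the symplectic form and the complex structure here are the standard ones. If $F$ defines a compact strictly pseudoconvex hypersurface, then $e^{aF}$ is strictly plurisubharmonic near it for large $a$. So the theorem can be restated as follows.

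\begin{corollary}
For $n\ge 3$ there is a smooth proper function $H:\C^n\to\R$ with a regular level $Y\simeq S^{2n-1}$, such that $H$ is strictly plurisubharmonic near $Y$ and its Hamiltonian flow has no periodic orbit on $Y$.
\end{corollary}

\begin{remark}
The complex tangencies of a strictly pseudoconvex hypersurface $Y$ form a contact structure, and the domain bounded by $Y$, with the form $\omega_0$, is a weak filling of it in the sense of \cite{mnw}. Thus in Viterbo's theorem one cannot replace boundaries of strong fillings by boundaries of weak fillings, even when the boundary is a sphere.
\end{remark}

\subsection{Idea of the proof}

As in \cite{gin95,her}, we start from an irrational ellipsoid and break its $n$ closed characteristics with plugs. Following Wilson \cite{wil}, a plug has two halves. The first half traps some trajectories on an aperiodic invariant set, and the second undoes what the first did to all other trajectories. Normally the second half is a mirror image of the first. This is of no use to us, since it reverses the sign of the curvature at the invariant set.

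Instead, write $\C^n=\C_w\times\C^{n-1}_z$ and regard a hypersurface as a family of curves in the $w$ plane. If the family depends on $z$ only through Poisson commuting functions, then the effect of the hypersurface on passing trajectories is the Hamiltonian flow of the area under the curves. So it is enough for the two halves to have opposite area functions.

For each half we attach a thin tube along an isotropic circle, in the manner of Eliashberg's pseudoconvex handles \cite{eli}, \cite[Ch.\ 4, 8]{ce}. We close the tube with a cap whose height, up to an additive and a multiplicative constant, is roughly
\[
S=-4\op{arcsinh}(u(z)/\epsilon).
\]
This function is odd in $u$, so opposite choices of $u$ give opposite areas. It also satisfies $|S''|\le (S')^2/4$, which keeps the cap pseudoconvex however steep it is, provided that $u$ is strictly plurisubharmonic. A perturbation of size $\epsilon$ then makes the cap vertical along an invariant set.

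Three problems remain. First, $u$ and $-u$ cannot both be strictly plurisubharmonic. We arrange that each becomes so after its own small symplectic change of coordinates. Second, the last perturbation may make the Levi form slightly negative. We repair this with a linear symplectic map which is not complex linear. Third, the tubes themselves disturb the flow. After rescaling by a parameter $\kappa$, this disturbance is bounded by $\kappa$ times a power of the height of the tube. We can take $\epsilon=\kappa^7$, so the height is only $O(\log(1/\kappa))$, and the disturbance can be cancelled by a shallow graph.

\subsection{Questions for further research}

\begin{question}
Does Theorem~\ref{thm:main} hold for $n=2$? Our construction does not apply there, because it needs an embedded circle in $\C^{n-1}$ bounding zero symplectic area.
\end{question}

\begin{question}
Can the hypersurface in Theorem~\ref{thm:main} be real analytic? Can the compact domain that it bounds be polynomially convex?
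\end{question}

\paragraph{The rest of the paper.}
In \S\ref{sec:reduction} we deduce Theorem~\ref{thm:main} from the existence of a plug. In \S\ref{sec:transverse} we prepare the maps and functions of $z$ that the plug requires. In \S\ref{sec:plug} we build the plug.

\section{Reduction to a local statement}
\label{sec:reduction}

\subsection{Inserts in a paraboloid}

Let $m=n-1\ge 2$. On $\C\times\C^m$ use coordinates $w=s+it$ and $z_j=x_j+iy_j$. Fix $b_1,\ldots,b_m>0$, and for a small parameter $\kappa>0$ put
\[
\omega_z=\sum_{j=1}^m b_j\,dx_j\wedge dy_j,\qquad \omega_\kappa=\kappa\,ds\wedge dt+\omega_z.
\]
The letters $c$ and $C$ will denote positive constants independent of $\kappa$, which may change from line to line. Our convention for Hamiltonian vector fields is $\omega(X_F,\cdot)=-dF$. The characteristics of $\{F=0\}$ for $\omega_\kappa$ are then the trajectories of
\begin{equation}
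\label{eqn:field}
F_s\,\partial_t-F_t\,\partial_s+\kappa X^z_F,
\end{equation}
where $X_F^z$ is the Hamiltonian vector field of $F(w,\cdot)$ for $\omega_z$.

Our local model is the strictly pseudoconvex paraboloid
\[
\Pi=\{s+|z|^2=0\}.
\]
Its characteristics are given by $z(t)=U_tz_0$, where $U_t$ multiplies $z_j$ by $e^{2i\kappa t/b_j}$. We call $z_0\in\C^m$ the {\bf label\/} of the characteristic.

\begin{definition}
An {\bf insert\/} on the interval $[t_0,t_1]$ is a properly embedded hypersurface which agrees with $\Pi$ outside a compact subset of $\{t_0<t<t_1\}$, and which is diffeomorphic to $\Pi$ by a map equal to the identity outside such a subset. A characteristic entering at $t=t_0$ is {\bf trapped\/} if it never reaches $t=t_1$. The {\bf holonomy\/} of the insert sends the label at $t=t_0$ of an untrapped characteristic to its label at $t=t_1$.
\end{definition}

The map $(w,z)\mapsto(w+ia,U_az)$ is holomorphic and symplectic, and it preserves $\Pi$ and all labels. So we can move an insert along the $t$ axis without changing its holonomy or its pseudoconvexity. Placing inserts on consecutive intervals composes their holonomies.

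\begin{proposition}
\label{prop:plug}
Let $\ell>0$. For all sufficiently small $\kappa$ there is a strictly pseudoconvex insert on $[0,12\ell/\kappa]$ such that:
\begin{description}
\item{(a)} It agrees with $\Pi$ outside the set where $|z|\le C$ and $|s|\le C\log(1/\kappa)$.
\item{(b)} It has no closed characteristic.
\item{(c)} Its holonomy is the identity wherever it is defined.
\item{(d)} The characteristic entering with label $0$ is trapped.
\end{description}
\end{proposition}

\subsection{Proof of Theorem~\ref{thm:main}, assuming Proposition~\ref{prop:plug}}

{\em Step 1.\/} We flatten an ellipsoid near one point of each closed characteristic.

Let $Z_1,\ldots,Z_n$ be the coordinates on $\C^n$. Choose $a_1,\ldots,a_n$ close to $1$ with pairwise irrational ratios. The ellipsoid $\sum_j|Z_j|^2/a_j=1$ has exactly $n$ closed characteristics, one in each coordinate axis. The map
\[
\sqrt{a_j}+x+iy\longmapsto (a_j+2\sqrt{a_j}\,x)^{1/2}e^{iy/\sqrt{a_j}}
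\]
preserves area and agrees with the identity to first order at $\sqrt{a_j}$. Its generating function vanishes to third order there. Cutting off this function at a small scale $r$ gives an area-preserving diffeomorphism $g_j$ of $\C$, supported within distance $r$ of $\sqrt{a_j}$ and equal to the above map near $\sqrt{a_j}$. As $r\to 0$, the map $g_j$ stays bounded in $C^2$ and tends to the identity in $C^1$. Let
\[
Y_0=\Big\{\sum_j|g_j(Z_j)|^2/a_j=1\Big\}.
\]
This is the image of the ellipsoid under a symplectomorphism.

For small $r$, the hypersurface $Y_0$ is strictly pseudoconvex. Indeed, at a point of $Y_0$ with $|Z_j-\sqrt{a_j}|\le r$, the other coordinates are $O(\sqrt r)$. A complex tangent vector $v$ at this point therefore satisfies $|v_j|^2\le Cr\sum_{k\neq j}|v_k|^2$, with $C$ independent of $r$. So the positive terms with $k\neq j$ dominate the Levi form.

{\em Step 2.\/} We insert the plugs.

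Fix $j$ and substitute
\[
Z_j=\sqrt{a_j}+\kappa w,\qquad Z_k=(\kappa b_k)^{1/2}z_k,\qquad b_k=2a_k/\sqrt{a_j}\qquad(k\neq j).
\]
This change of coordinates is holomorphic, and it turns $\omega_0$ into $\kappa\omega_\kappa$. For some $r'>0$ independent of $\kappa$, it identifies $Y_0$ with $\Pi$ in the region $\kappa|w|<r'$. The $j$th closed characteristic has label $0$.

Take $\ell<r'/24$. For small $\kappa$, property (a) lets us replace this piece of $Y_0$ by the insert from Proposition~\ref{prop:plug}. The change takes place in a neighborhood of $Y_0$ that shrinks as $\kappa\to0$. Doing this for each $j$ gives a strictly pseudoconvex sphere $Y$ in the prescribed neighborhood of the unit sphere.

Suppose that $Y$ has a closed characteristic. By (b) it is not contained in a plug, so it crosses each plug that it meets from one end to the other. By (c), replacing each crossing by the segment of $\Pi$ with the same label gives a closed characteristic of $Y_0$. This enters one of the plugs with label $0$, contradicting (d). \qed

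\section{Transverse dynamics}
\label{sec:transverse}

Fix $\ell>0$ for the rest of the paper.

\subsection{Holonomy of shallow graphs}

\begin{definition}
Consider a family of symplectomorphisms of $(\C^m,\omega_z)$, defined for small $\kappa$.
\begin{itemize}
\item The family is {\bf shallow\/} if it consists of time one maps of Hamiltonians $K:[0,1]\times\C^m\to\R$ which are supported in a fixed ball, are bounded in $C^2$ independently of $\kappa$, and satisfy $\|D_z^2K\|\le\ell/2$.
\item The family is {\bf negligible\/} if it is supported in a fixed ball and tends to the identity in $C^\infty$ as $\kappa\to0$.
\end{itemize}
\end{definition}

A negligible family has compactly supported generating functions tending to $0$ in $C^\infty$. Scaling these linearly gives Hamiltonian isotopies, so the family is shallow. Also, for any point of $\C^m$ there is a shallow map, with shallow inverse, sending $0$ to that point. To see this, cut off a linear Hamiltonian at a large radius.

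\begin{lemma}
\label{lem:graph}
For small $\kappa$, a shallow map is the holonomy of a strictly pseudoconvex insert on $[0,\ell/\kappa]$ with no closed or trapped characteristics. The insert agrees with $\Pi$ outside $\{|s|,|z|\le C\}$.
\end{lemma}

\begin{proof}
Choose $\beta:\R\to[0,1]$ with $0\le\beta'\le2$, equal to $0$ near $(-\infty,0]$ and to $1$ near $[1,\infty)$. Let
\[
F=s+|z|^2+\ell^{-1}\beta'(\kappa t/\ell)\,K\big(\beta(\kappa t/\ell),U_{-t}z\big).
\]
By \eqref{eqn:field}, on the graph $\{F=0\}$ we have $\dot t=1$, and $U_{-t}z$ follows the flow of $K$ from time $0$ to time $1$. All first and second derivatives of $F$ involving $t$ are $O(\kappa)$. Hence, writing $v=(v_w,v_z)$, we have
\[
\Lev F(v)\ge 4|v_z|^2-2|v_z|^2-C\kappa|v|^2.
\]
A complex tangent vector satisfies $|v_w|\le C|v_z|$, so this is positive for small $\kappa$.
\end{proof}

\subsection{Changing the sign of a Laplacian}

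\begin{lemma}
\label{lem:planar}
There are compactly supported functions $K:\C\to\R$, arbitrarily small in $C^2$, whose time one map $\psi$ has the following property. Near the curve $\Gamma=\{|\psi|=1\}$, the map $\psi$ is real analytic and $\Delta|\psi|^2<0$.
\end{lemma}

\begin{proof}
First use a coordinate $Z=X+iY$, with $Y$ taken modulo $2\pi$, and the form $dX\wedge dY$. Let $K_0$ be $\Im e^{-Z}$ times a compactly supported function of $X$ which equals $1$ on $[-2,2]$. For $|X|\le2$ its flow is
\[
\dot X=e^{-X}\cos Y,\qquad \dot Y=e^{-X}\sin Y,
\]
so that $\ddot X=-e^{-2X}$. For $|X|\le1$, the time $\eta$ map $\Psi_\eta$ therefore satisfies
\[
X\circ\Psi_\eta=X+\eta e^{-X}\cos Y-\tfrac12\eta^2e^{-2X}+O(\eta^3)
\]
in $C^2$. The first two terms are harmonic. So for small $\eta>0$ we have $\Delta(X\circ\Psi_\eta)<0$ on $|X|\le1$.

Now let $N$ be a large integer, put $Z=N\log z$, and let $K=\eta N^{-2}K_0$. As a function of $z$, this has $C^2$ norm $O(\eta)$, uniformly in $N$. The area form of the $z$ plane is $N^{-2}e^{2X/N}dX\wedge dY$. So as $N\to\infty$, the map $\psi$ converges smoothly to $\Psi_\eta$ in the coordinate $Z$, while $N(|z|^2-1)/2$ converges to $X$. The sign of a Laplacian does not depend on the holomorphic coordinate, so $\Delta|\psi|^2<0$ near $\Gamma$ for large $N$. Trajectories starting near $\Gamma$ stay in the region $|X|<2$, where $K$ is real analytic.
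\end{proof}

\subsection{Two commuting functions}
\label{sec:commuting}

Let $k_1=\cdots=k_{m-1}=1$ and $k_m=1-m$, so that $\sum_jk_j=0$. Consider the circle
\[
\gamma=\{(e^{ik_1\theta},\ldots,e^{ik_m\theta})\mid\theta\in\R\}\subset\C^m.
\]
Near $\gamma$, with $\theta_j=\arg z_j$, define
\[
p_j=\tfrac12b_j(|z_j|^2-1),\qquad q_j=\theta_j-k_j\theta_1,\qquad \mu=\sum_{j=1}^mk_jp_j,
\]
using the branch of $q_j$ that vanishes on $\gamma$. Then $\omega_z=d\mu\wedge d\theta_1+\sum_{j\ge2}dp_j\wedge dq_j$. For a small irrational number $\alpha>0$ and a small number $\chi_0>0$, let
\[
\chi=\mu^2+\sum_{j\ge2}(p_j^2+q_j^2),\qquad \nu=\mu+\alpha(\chi-\chi_0),\qquad \Lambda=\{\nu=0,\;\chi=\chi_0\}.
\]
The functions $\nu$ and $\chi$ Poisson commute, and $\chi$ is comparable to the squared distance to $\gamma$. On $\Lambda$ we have $\mu=0$. There the flow of $\nu$ turns $\theta_1$ at speed $1$ and rotates the nonzero vector $(p_j,q_j)_{j\ge2}$ at angular speed $2\alpha$. Hence
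\begin{equation}
\label{eqn:aperiodic}
\mbox{the flow of $\nu$ has no periodic orbit on $\Lambda$.}
\end{equation}

For each sign $\pm$, let $\psi_\pm$ act by the map $\psi$ of Lemma~\ref{lem:planar} on the coordinates $z_j$ with $\pm k_j<0$, and by the identity on the others. Cut off its Hamiltonian outside a fixed large ball, and take $K$ small enough that $\psi_\pm$ and their inverses are shallow. Define
\[
\gamma_\pm=\psi_\pm^{-1}(\gamma),\qquad u_\pm=\pm\,\nu\circ\psi_\pm,\qquad\chi_\pm=\chi\circ\psi_\pm.
\]
Near $\gamma_\pm$, the function $\pm\mu\circ\psi_\pm$ is a sum of strictly subharmonic functions of the separate coordinates. For $j_+=1$ and $j_-=m$, the term in $z_{j_\pm}$ is a positive multiple of $|z_{j_\pm}|^2$ plus a constant. So we can fix $\alpha$ small enough that near $\gamma_\pm$,
\begin{equation}
\label{eqn:upsh}
D^2u_\pm(V,V)+D^2u_\pm(V',V')\ge c\big(|V|^2+|V'|^2\big)
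\end{equation}
for all $V,V'\in\C^m$ such that $V'_j=iV_j$ whenever $j\neq j_\pm$. This condition does not involve $\chi_0$, which we choose in \S\ref{sec:cap}.

\section{Construction of the plug}
\label{sec:plug}

In \S\S\ref{sec:tube}--\ref{sec:holonomy} we build one half of the plug for each sign. In those subsections we write $u,\chi,\gamma$ for $u_\pm,\chi_\pm,\gamma_\pm$. All numerical constants are chosen the same for both signs.

For a real function $f$, write $\partial f(v)=(df(v),df(iv))\in\R^2$. We usually omit $v$. Both $\partial f$ and $\Lev f$ are independent of the choice of holomorphic coordinates, and the chain rule reads
\begin{equation}
\label{eqn:chain}
\Lev\big(g(f_1,\ldots,f_k)\big)=\sum_ig_i\,\Lev f_i+\sum_{i,j}g_{ij}\,\langle\partial f_i,\partial f_j\rangle.
\end{equation}

\subsection{Attaching a tube}
\label{sec:tube}

Fix a smooth nondecreasing function $\vartheta$, equal to $0$ on $(-\infty,\frac14]$ and to $1$ on $[\frac12,\infty)$.

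\begin{lemma}
\label{lem:tube}
There exist constants $c_0,T>0$ and $s_1>1$, and a smooth function $\tau:\R\to[0,1)$ with $\tau'>0$ on $[s_1-1,\infty)$ and $\tau(s)=1-1/s$ for large $s$, with the following property. For all sufficiently small $\delta,\rho>0$ there is a properly embedded strictly pseudoconvex hypersurface $N$ such that:
\begin{description}
\item{(a)} In $\{s\le s_1\}$, $N$ agrees with $\Pi$ outside a compact subset of $\{|t|<T\}$. In $\{s\ge s_1-1\}$, it is the zero set of
\[
F_0=t^2+\chi+\delta\rho^2\,\vartheta(\chi/\rho^2)\,\tau(s)-\rho^2.
\]
\item{(b)} On $\{s\ge s_1-1,\;t^2+\chi\le2\rho^2\}$, the Hessian of $F_0$ is bounded and $\Lev F_0\ge c_0|v|^2$.
\item{(c)} The projection $N\to\C^m$ is a submersion. Let $N_z$ be its fiber over $z$, and let $s_2\ge s_1$. If $F_0(s_2,0,z)>0$, or if $z$ is not near $\gamma$, then $N_z$ is a line contained in $\{s<s_2\}$. If $F_0(s_2,0,z)<0$, then $N_z\cap\{s\le s_2\}$ consists of two half-lines, joining $t=-\infty$ and $t=+\infty$ to points of $\{s=s_2\}$ with $t<0$ and $t>0$ respectively.
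\end{description}
\end{lemma}

\begin{proof}
There are four steps. The first three adapt the standard construction of pseudoconvex handles \cite{eli,ce}.

{\em Step 1.\/} We choose holomorphic coordinates adapted to $\gamma$.

The $j$th coordinate of $\gamma$ runs $k_j$ times around a real analytic Jordan curve $\Gamma_j$ enclosing area $\pi$. This curve is either the unit circle or the curve $\Gamma$ of Lemma~\ref{lem:planar}. Extend its angle parameter to a holomorphic coordinate $\zeta_j\in\C/2\pi\Z$. Let $\xi_j=\zeta_j-k_j\zeta_1$, using the branch that vanishes on $\gamma$. Define
\[
R=c\sum_j\big((\Im\zeta_j)^2+(\Re\xi_j)^2\big).
\]
This is a nonnegative, strictly plurisubharmonic quadratic form in local holomorphic coordinates. It is comparable to the squared distance to $\gamma$, and we take $c$ small enough that $R\le\chi$.

By the Cauchy--Kovalevskaya theorem there is a harmonic function $h_j$ near $\Gamma_j$ which agrees with $|z_j|^2$ to first order along $\Gamma_j$. The difference $|z_j|^2-h_j$ has Laplacian $4$, so it is comparable to $(\Im\zeta_j)^2$. The flux of $h_j$ through $\Gamma_j$ is $4\pi$. Since $\sum_jk_j=0$, the function $\sum_jh_j$ has a single-valued harmonic conjugate near $\gamma$. Subtracting a small positive multiple of $\sum_j\xi_j^2$, we obtain a holomorphic function $f$ near $\gamma$ such that
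\[
|z|^2=\Re f+Q,\qquad cR\le Q\le CR.
\]
Put $s'+it'=w+f(z)$. Then $\Pi=\{s'+Q=0\}$. Write $D=(t')^2+R$.

{\em Step 2.\/} We make the hypersurface a level set of $s'+aD$ near $\{D=0\}$.

Add to $Q$ a small positive multiple of $(t')^2$, cut off outside a neighborhood $\{D\le r_1^2\}$. Call the result $Q_1$. The graph $\{s'+Q_1=0\}$ is still strictly pseudoconvex. On $\{D\le r_1^2\}$, the function $Q_1$ is strictly plurisubharmonic, and $Q_1\ge3aD$ for some small $a>0$.

The function $Q_2=a(r_1^2+D)$ is also strictly plurisubharmonic. It is less than $Q_1$ where $D=r_1^2$, and greater than $Q_1$ where $D=0$. On $\{D\le r_1^2\}$, replace $Q_1$ by a regularized maximum of $Q_1$ and $Q_2$. This is smooth and strictly plurisubharmonic, and it equals the maximum except where $|Q_1-Q_2|$ is small; see \cite[Lem.\ I.5.18]{dem}. For some small $r_0>0$, the new graph is given near $\{D\le r_0^2\}$ by
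\[
D=\varphi(s')^2,\qquad\varphi(s')=(-s'/a-r_1^2)^{1/2}.
\]

{\em Step 3.\/} We draw out a tube by changing $\varphi$ where $\varphi<r_0$.

We claim that for any positive function $\varphi$, the hypersurface $\{D=\varphi(s')^2\}$ is strictly pseudoconvex provided that
\begin{equation}
\label{eqn:shape}
\varphi\varphi''<1.
\end{equation}
Let $G=\varphi^2$. The vectors $\partial s'$ and $\partial t'$ are orthogonal and of equal length, so
\[
\Lev(D-G)=(2-G'')|\partial s'|^2+\Lev R.
\]
On a complex tangent vector we have $\partial R=G'\partial s'-2t'\partial t'$. The Cauchy--Schwarz inequality for the quadratic form $R$ then gives
\[
(G')^2|\partial s'|^2\le|\partial R|^2\le2R\,\Lev R\le2G\,\Lev R.
\]
So the Levi form is positive if $G''<2$, and more generally if $2G(G''-2)<(G')^2$. The last inequality is equivalent to \eqref{eqn:shape}.

Choose $s_0$ such that $s\ge s_0$ implies $s'\ge2$ for $z$ near $\gamma$. Choose $s_*$ such that $s\le s_0+1$ implies $s'\le s_*$. We now continue $\varphi$, subject to \eqref{eqn:shape}, so that $\varphi'\le0$ and
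\begin{equation}
\label{eqn:radius}
\begin{gathered}
\varphi'<0\mbox{ for }s'\le s_*,\qquad\varphi=\rho\mbox{ wherever }\varphi'=0,\\
\varphi=\rho\mbox{ for }s'\ge s_*+2,\qquad\|\varphi\|_{C^2[1,\infty)}=O(\rho).
\end{gathered}
\end{equation}
For a decreasing function $\varphi$, regard $p=(\varphi')^2/2$ as a function of $\log\varphi$. Its derivative is $\varphi\varphi''$. So if $\rho$ is small, then as $\varphi$ decreases from $r_0$ we can lower $p$ to $1$, hold it there until $\varphi$ is a bounded multiple of $\rho$, and then lower it to size $\rho^2$, with slope about $1/2$ in the two descents. This uses an $s'$ interval of length $\int d\varphi/\sqrt{2p}\le r_0+O(\rho)$, so it ends at some $s_b\in(-1,1)$. From there set $\varphi=\rho(1+g(s'-s_b))$, where $g$ is a fixed smooth function with $g'<0$ on $(-\infty,s_*+1)$ and $g=0$ afterwards. Smoothing $p$ at the junctions gives \eqref{eqn:radius}.

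{\em Step 4.\/} We straighten and taper the tube.

Let $\beta=\beta(s')$ be nondecreasing, equal to $0$ near $s'\le1$ and to $1$ for $s'\ge2$. Define
\[
D_\beta=\big(t+(1-\beta)\Im f\big)^2+(1-\beta)R+\beta\chi.
\]
This vanishes along $\{z\in\gamma,\;t=-(1-\beta)\Im f\}$ and is comparable to the squared distance to that surface. The surface has no complex tangent line, since it projects onto the curve $\gamma$ with one-dimensional fibers. So $D_\beta$ is strictly plurisubharmonic near the surface, uniformly in $s'$.

Choose $\tau$ as in the statement, with $\tau=0$ for $s\le s_0$ and $\tau'>0$ for $s>s_0$. For $s'\ge1$, define $N$ as the zero set of
\[
F=D_\beta-G(s')+\delta\rho^2\,\vartheta(\chi/\rho^2)\,\tau(s).
\]
Where $D_\beta=O(\rho^2)$, the last two terms have Hessian $O(\rho^2+\delta)$. This proves strict pseudoconvexity. It also proves (a) and (b), if $s_1$ and $T$ are large.

Outside the tube, each fiber $N_z$ is a graph over part of the $t$ axis. In the tube it has the form $(t-t_0(s,z))^2=M(s,z)$, where
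\[
M_s=G'-\beta'(\chi-R)-\delta\rho^2\vartheta\tau'\le0.
\]
We have $M_s<0$ wherever $M=0$. Indeed, if $G'=0$ at such a point, then $s>s_0$ and $\chi\ge\rho^2/2$, so that $\vartheta\tau'>0$. This proves (c).
\end{proof}

\subsection{Capping the tube}
\label{sec:cap}

Define $E:\R\to\R$ by $E(x)=0$ for $x\le0$ and $E'(x)=e^{x-1/x}$ for $x>0$. Then $E$ is smooth and $E''\ge E'\ge0$. Let $E^{-1}$ be the inverse of $E|_{[0,\infty)}$. Fix $\delta<1/8$ and $\rho<1$ as in Lemma~\ref{lem:tube}, small enough that
\begin{equation}
\label{eqn:delta}
\delta^2E'(x)\le c_0/8\quad\mbox{whenever }E(x)\le1,
\end{equation}
and that $|u|\le1$ and \eqref{eqn:upsh} hold on $\{\chi\le2\rho^2\}$. Here we take $\chi_0=\rho^2/8$. Set
\[
W=(\chi-\chi_0)^2,\qquad\epsilon=\kappa^7,\qquad L=5\log(1/\epsilon).
\]

Fix a smooth function $B(\sigma,t,\chi)$ with values in $[0,1]$, supported in
\[
|\sigma|\le1,\qquad|t|\le\rho/4,\qquad|\chi-\chi_0|\le\rho^2/32.
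\]
We require that $B$ is even in $\sigma$, that $\sigma B_\sigma\le0$, and that $B=1$ exactly at $(0,0,\chi_0)$. Define
\[
P(\sigma,t,\chi)=\epsilon\Big(\sinh\frac\sigma4-\frac{\sigma B}4\Big)+\frac{\sigma W}{L^2}.
\]
Then $P$ is odd in $\sigma$, and
\[
P_\sigma=\frac\epsilon4\Big(\cosh\frac\sigma4-B-\sigma B_\sigma\Big)+\frac W{L^2}
\]
is positive except at $(0,0,\chi_0)$, where it vanishes. So the equation
\begin{equation}
\label{eqn:S}
u+P(S,t,\chi)=0
\end{equation}
defines a continuous function $S(u,t,\chi)$. It is odd in $u$, it is smooth except at $(0,0,\chi_0)$, and it satisfies $|S|\le L$ for $|u|\le1$ when $\kappa$ is small.

Let $\widehat Y$ be the hypersurface which equals $N$ for $s\le s_1$, and which for $s\ge s_1$ is the zero set of
\begin{equation}
\label{eqn:F1}
F_1=F_0+E(\delta s-2L-S).
\end{equation}
It agrees with $N$ for $s\le L/\delta$, and it is contained in $\{s\le CL\}$.

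Call a point of $\widehat Y\cap\{s\ge s_1\}$ {\bf central\/} if $(S,t,\chi)$ lies in the support of $B$. At such a point $t^2+\chi<\rho^2/4$. So nearby we can solve $F_1=0$ for $S$, and $\widehat Y$ is defined, with the same coorientation, by the smooth function
\begin{equation}
\label{eqn:F2}
F_2=u+P(\sigma,t,\chi),\qquad\sigma=\delta s-2L-E^{-1}(\rho^2-t^2-\chi).
\end{equation}
Here $\partial_sF_2=\delta P_\sigma$. This is positive except on
\[
\widehat\Lambda=\{\sigma=t=u=0,\;\chi=\chi_0\},
\]
where $dF_2=du\neq0$.

Near a noncentral point, $S$ is smooth and independent of $t$, so $\partial_tF_1=2t$. If $t=0$, then either $E>0$ or $\chi\ge\rho^2/2$, and in both cases $\partial_sF_1>0$. Thus $\widehat Y$ is smooth, and its projection to $\C^m$ is a submersion away from $\widehat\Lambda$.

The same reasoning shows that the hypersurface stays smooth as we scale $B$ down to zero. At the end of this deformation the projection is a submersion everywhere, and every fiber is a line. Hence $\widehat Y$ is an insert on $[-T,T]$.

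\subsection{Pseudoconvexity of the cap}
\label{sec:levi}

\begin{lemma}
\label{lem:levi}
For small $\kappa$ there is a symplectomorphism $\Theta$ of $(\C\times\C^m,\omega_\kappa)$ such that $\Theta^{-1}(\widehat Y)$ is a strictly pseudoconvex insert on $[-T,T]$ with the same holonomy as $\widehat Y$. This insert agrees with $\Pi$ outside $\{|z|\le C,\;|s|\le CL\}$.
\end{lemma}

\begin{proof}
There are three steps.

{\em Step 1.\/} We define $\Theta$ and collect some inequalities.

Let $j=j_\pm$. The flow of $-\kappa^3\Im(wz_j)$ is
\[
\dot w=\kappa^2\,\overline{z_j},\qquad\dot z_j=\kappa^3b_j^{-1}\,\overline w.
\]
Its time one map $\Theta_0$ is real linear and within $O(\kappa^2)$ of the identity. It fixes $z_k$ for $k\neq j$, and it sends $z_j$ to $\eta_0z_j+\eta_1\overline w$, where $\eta_0\ge1$ and $\eta_1\ge c\kappa^3$.

Multiply the Hamiltonian by a fixed function of $(t,z)$, compactly supported in $\{|t|<T\}$ and equal to $1$ near $\{t^2+\chi\le2\rho^2\}$. Let $\Theta$ be the resulting time one map. Since $\kappa^3L\to0$, we have $\Theta=\Theta_0$ near $\Theta^{-1}(\widehat Y\cap\{s\ge s_1\})$. On bounded sets, $\Theta$ tends to the identity in $C^\infty$. So $\Theta^{-1}(\widehat Y\cap\{s\le s_1\})$ is strictly pseudoconvex for small $\kappa$. The only assertion left to prove is pseudoconvexity of the remaining part.

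For the rest of the proof we pull back all functions by $\Theta_0$ without changing notation. Given $v$, let $V$ and $V'$ be the $z$ components of $\Theta_0v$ and $\Theta_0(iv)$, and write $\|v\|^2=|V|^2+|V'|^2$. We have $|V_j|^2+|V'_j|^2=2\eta_0^2|v_j|^2+2\eta_1^2|v_w|^2$. Together with \eqref{eqn:upsh}, this gives
\begin{equation}
\label{eqn:gain}
\Lev u\ge c\|v\|^2,\qquad\|v\|^2\ge c\kappa^6|v|^2.
\end{equation}
Since $W$ is the square of a fixed function of $z$, and $\Theta_0$ is linear,
\begin{equation}
\label{eqn:W}
|\Lev W|\le C\|v\|^2,\qquad|\partial W|^2\le CW\|v\|^2.
\end{equation}
Finally, for small $\kappa$, Lemma~\ref{lem:tube}(b) and the linearity of $\Theta_0$ give
\begin{equation}
\label{eqn:F0}
\Lev F_0\ge\tfrac12c_0|v|^2,\qquad\Lev s=0,\qquad|\partial s|^2\le2|v|^2.
\end{equation}

{\em Step 2.\/} We treat noncentral points.

Near such a point, \eqref{eqn:S} reads $u+\epsilon\sinh(S/4)+SW/L^2=0$. Applying \eqref{eqn:chain} gives
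\[
P_\sigma\Lev S=-\Lev u-\frac S{L^2}\Lev W-P_{\sigma\sigma}|\partial S|^2-\frac2{L^2}\langle\partial S,\partial W\rangle.
\]
Here $|S|\le L$, and $|P_{\sigma\sigma}|\le P_\sigma/4$, and $P_\sigma\ge W/L^2$. By \eqref{eqn:W},
\[
\frac2{L^2}|\partial S||\partial W|\le\frac{P_\sigma}4|\partial S|^2+\frac{4|\partial W|^2}{L^4P_\sigma}\le\frac{P_\sigma}4|\partial S|^2+\frac C{L^2}\|v\|^2.
\]
By \eqref{eqn:gain}, for large $L$ the term $-\Lev u$ absorbs all the multiples of $\|v\|^2$. Therefore $\Lev S\le\frac12|\partial S|^2$. Using this, together with $E''\ge E'$ and \eqref{eqn:F0}, we obtain
\[
\begin{split}
\Lev F_1&=\Lev F_0+E''\,|\delta\,\partial s-\partial S|^2-E'\Lev S\\
&\ge\Lev F_0+E'\big(|\delta\,\partial s-\partial S|^2-\tfrac12|\partial S|^2\big)\\
&\ge\Lev F_0-\delta^2E'\,|\partial s|^2.
\end{split}
\]
On the hypersurface we have $E\le\rho^2<1$. So by \eqref{eqn:delta} and \eqref{eqn:F0}, the last line is at least $\frac14c_0|v|^2$.

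{\em Step 3.\/} We treat central points.

At these points, the function $\sigma$ in \eqref{eqn:F2} and its first two derivatives are bounded independently of $\kappa$. The function $x\mapsto-E^{-1}(\rho^2-x)$ is convex, and its derivative is bounded below by a positive constant on $[0,\rho^2/4]$. Also $F_0=t^2+\chi-\rho^2$ here. So \eqref{eqn:F0} gives $\Lev\sigma\ge c_1|v|^2$ for some $c_1>0$.

The part of $P$ with coefficient $\epsilon$ has Hessian $O(\epsilon)$. Hence
\[
\Lev F_2\ge\Lev u-C\epsilon|v|^2+\frac1{L^2}\big(W\Lev\sigma+2\langle\partial\sigma,\partial W\rangle+\sigma\Lev W\big).
\]
By \eqref{eqn:W} we have $2|\partial\sigma||\partial W|\le c_1W|v|^2+C\|v\|^2$. So the last parenthesis is at least $-C\|v\|^2$. Using \eqref{eqn:gain}, we conclude that
\[
\Lev F_2\ge(c-CL^{-2})\|v\|^2-C\kappa^7|v|^2,
\]
and that this is positive for small $\kappa$ and $v\neq0$.
\end{proof}

\subsection{Holonomy of the capped tube}
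\label{sec:holonomy}

For $\chi\le\rho^2/4$, put $a(\chi)=(\rho^2-\chi)^{1/2}$ and define
\[
J_1(u,\chi)=\frac1\delta\int_{-a(\chi)}^{a(\chi)}S(u,t,\chi)\,dt.
\]
Let $J_{\op{sing}}$ be $J_1$ times a fixed function of $\chi$ which equals $1$ for $|\chi-\chi_0|\le\rho^2/16$ and vanishes for $|\chi-\chi_0|\ge\rho^2/10$. As a function of two real variables, $J_{\op{sing}}$ is the same for both signs. It is odd in $u$ and smooth away from $(0,\chi_0)$.

Let $\Phi_\pm$ be the time one map of the Hamiltonian $-\kappa J_{\op{sing}}(u,\chi)$ on $\C^m\setminus\psi_\pm^{-1}(\Lambda)$. This is well defined, because the flow preserves $u$ and $\chi$.

\begin{lemma}
\label{lem:holonomy}
For small $\kappa$, the insert $\widehat Y$ has no closed characteristic. There are negligible families $A_\pm$ and $A'_\pm$ such that its holonomy is
\[
A_\pm\circ\Phi_\pm\circ A'_\pm,
\]
and such that a label $z$ is trapped exactly when $A'_\pm(z)\in\psi_\pm^{-1}(\Lambda)$.
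\end{lemma}

\begin{proof}
Fix numbers
\[
(1-\delta)\rho^2<\chi_1<\chi_2<\chi_3<(1-\delta\tau(s_1))\rho^2.
\]
We regard points far from $\gamma$ as belonging to $\{\chi\ge\chi_3\}$. There are four steps.

{\em Step 1.\/} We solve for the flow in the region $s\ge s_1$, $\chi\le\chi_3$.

The defining functions depend on $z$ only through the commuting functions $u$ and $\chi$. So by \eqref{eqn:field}, both are conserved. The fiber over $z$ is an arc with its two endpoints on $\{s=s_1\}$, and $w$ moves along it from the endpoint with $t<0$ towards the endpoint with $t>0$.

If $(u,\chi)=(0,\chi_0)$, then the motion of $w$ has one rest point, corresponding to $\widehat\Lambda$. A characteristic entering with these values is trapped. On $\widehat\Lambda$ itself, the vector field \eqref{eqn:field} for $F_2$ is $\kappa X_u$, which has no periodic orbit by \eqref{eqn:aperiodic}.

For all other values of $(u,\chi)$, the point $w$ traverses the arc in finite time. Let $J(u,\chi)$ be the area between the arc and the line $s=s_1$. For a defining function $F(w,u,\chi)$, the time element is arc length divided by $|\nabla_wF|$. By the first variation of area, the time integrals of $F_u$ and $F_\chi$ are $-J_u$ and $-J_\chi$. So during the passage, $z$ moves by the time one map of $-\kappa J(u,\chi)$.

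{\em Step 2.\/} We show that $J_{\op{reg}}=J-J_{\op{sing}}$ is smooth, and that each of its derivatives is bounded by a constant times a power of $L$. It follows that
\begin{equation}
\label{eqn:Jreg}
\kappa J_{\op{reg}}\to0\quad\mbox{in $C^\infty$ as $\kappa\to0$.}
\end{equation}

For $\chi\le\rho^2/4$, the region under the arc is
\[
|t|\le a,\qquad s_1\le s\le\delta^{-1}\big(2L+S+E^{-1}(a^2-t^2)\big).
\]
Therefore
\[
J-J_1=2a\Big(\frac{2L}\delta-s_1\Big)+\frac2\delta\int_0^\infty\big(a^2-E(x)\big)_+^{1/2}\,dx.
\]
This is a smooth function of $\chi$ with derivatives $O(L)$. The claim follows for $|\chi-\chi_0|\le\rho^2/16$.

Now suppose that $|\chi-\chi_0|\ge\rho^2/20$. Then $B=0$, so $S$ does not depend on $t$. At solutions of \eqref{eqn:S} we have $P_\sigma\ge cL^{-2}$, and every derivative of $P$ is bounded. So each derivative of $S$, and hence of $J_{\op{sing}}$, is bounded by a power of $L$. The same is true of $M=-F_1|_{t=0}$ where $M\ge0$, and
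\[
J=2\int_{s_1}^{CL}M_+^{1/2}\,ds.
\]
We have $M\ge c$ at $s=s_1$. Moreover $M_s\le-cL^{-2}$ wherever $0\le M\le\rho^2/8$. If $\chi\ge\rho^2/2$, this holds because $\tau'(s)\ge cL^{-2}$ on $[s_1,CL]$. If $\chi\le\rho^2/2$, it holds because $E\ge\rho^2/4$, so that $E'\ge c$.

Split the integral using a cutoff function of $M$ supported near $M=0$. In the piece away from $M=0$, differentiate under the integral sign. In the piece near $M=0$, first take $M$ as the variable of integration and then differentiate. Both pieces satisfy the required bounds.

{\em Step 3.\/} We treat the bounded part of the hypersurface.

On $\{s\le s_1\}$, and on $\{\chi\ge\chi_1\}$, the hypersurface $\widehat Y\cap\{|t|\le T\}$ agrees with $N$, and $s$ is bounded above independently of $\kappa$. When $\kappa=0$, the vector field \eqref{eqn:field} on $N$ is nonvanishing and tangent to the fibers described in Lemma~\ref{lem:tube}(c). By smooth dependence on $\kappa$, following characteristics defines three maps:
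\begin{itemize}
\item $I_0$, on $\{\chi\le\chi_3\}$, sends a label at $t=-T$ to the value of $z$ on arrival at $s=s_1$.
\item $I_1$, on $\{\chi\le\chi_3\}$, sends the value of $z$ on return to $s=s_1$ to the label at $t=T$.
\item $I_2$, on $\{\chi\ge\chi_1\}$, sends a label at $t=-T$ to the label at $t=T$.
\end{itemize}
Each tends to the identity in $C^\infty$ as $\kappa\to0$.

Let $\lambda_z$ be a primitive of $\omega_z$. The form $\kappa s\,dt$ is exact on each of the cross sections $\{t=\pm T\}$ and $\{s=s_1\}$. Apply Stokes' theorem to $\kappa s\,dt+\lambda_z$ on a cylinder of characteristics. This shows that the three maps preserve the integral of $\lambda_z$ over every loop. In particular they are symplectic, and $I_0$ has a single-valued generating function. Cutting off that function gives a negligible family $A'_\pm$ which equals $I_0$ on $\{\chi\le\rho^2/2\}$.

{\em Step 4.\/} We put the pieces together.

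Let $\Phi_{\op{reg}}$ be the time one map of $-\kappa J_{\op{reg}}(u,\chi)$. This Hamiltonian commutes with $J_{\op{sing}}(u,\chi)$. So by Step 1, the holonomy on $\{\chi\le\chi_2\}$ is
\[
I_1\circ\Phi_{\op{reg}}\circ\Phi_\pm\circ I_0.
\]
The map $\Phi_\pm$ is the identity where $\chi\ge\rho^2/4$. Hence $I_1\circ\Phi_{\op{reg}}\circ I_0$ agrees with $I_2$ on $\{\chi_1\le\chi\le\chi_2\}$. These two maps patch together to a map $\Psi$, which is negligible by \eqref{eqn:Jreg}. The formula for the holonomy follows, with $A_\pm=\Psi\circ(A'_\pm)^{-1}$. The description of the trapped labels follows from Step 1.

Finally, for $\kappa=0$, and hence by compactness for small $\kappa$, a trajectory starting at a point with $s\le s_1$ or $\chi\ge\chi_2$ either reaches $\{t>T\}$ or enters $\{s>s_1,\;\chi<\chi_2\}$. By Steps 1 and 3, a trajectory in the latter region either goes on to reach $\{t>T\}$, or converges to $\widehat\Lambda$ from outside, or lies in $\widehat\Lambda$. None of these trajectories is closed.
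\end{proof}

\subsection{Proof of Proposition~\ref{prop:plug}}

We return to the notation of \S\ref{sec:commuting}. Let $\Phi$ be the time one map of $-\kappa J_{\op{sing}}(\nu,\chi)$ on $\C^m\setminus\Lambda$. Since $J_{\op{sing}}$ is odd in its first variable,
\[
\Phi_+=\psi_+^{-1}\circ\Phi\circ\psi_+,\qquad\Phi_-=\psi_-^{-1}\circ\Phi^{-1}\circ\psi_-.
\]
By Lemmas~\ref{lem:levi} and \ref{lem:holonomy}, for each sign there is a strictly pseudoconvex insert $Y_\pm$, with no closed characteristic, whose holonomy is
\[
A_\pm\circ\psi_\pm^{-1}\circ\Phi^{\pm1}\circ\psi_\pm\circ A'_\pm.
\]

Choose a shallow map $\phi$, with shallow inverse, such that $\phi(0)\in\Lambda$. For a shallow map $g$, let $[g]$ denote the insert given by Lemma~\ref{lem:graph}. Take $\kappa$ small enough that $2T<\ell/\kappa$. Place the following twelve inserts on consecutive intervals of length $\ell/\kappa$, in order of increasing $t$:
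\begin{gather*}
[\phi],\quad[\psi_+^{-1}],\quad[(A'_+)^{-1}],\quad Y_+,\quad[A_+^{-1}],\quad[\psi_+],\\
[\psi_-^{-1}],\quad[(A'_-)^{-1}],\quad Y_-,\quad[A_-^{-1}],\quad[\psi_-],\quad[\phi^{-1}].
\end{gather*}
The result is a strictly pseudoconvex insert satisfying (a). Characteristics cross from one piece to the next only in the direction of increasing $t$, so (b) holds. The trapped labels are the points of $\phi^{-1}(\Lambda)$, which gives (d). On all other labels the holonomy is
\[
\phi^{-1}\circ\Phi^{-1}\circ\Phi\circ\phi=\op{id},
\]
which gives (c). This proves Proposition~\ref{prop:plug}, and with it Theorem~\ref{thm:main}. \qed

\end{document}
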